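\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exa}{Example}

\newcommand{\dinv}{\operatorname{dinv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\last}{\operatorname{last}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\lf}{\operatorname{leaf}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Tam}{\textsc{Tam}}

\title{Tamari intervals count maps on all surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Several families of Tamari intervals are equinumerous with families of planar maps. We show that the relation extends to every genus. Our main result is an exact formula for rooted bipartite maps on all closed surfaces, orientable or not, counted by vertices of each colour, face degrees and the non-orientability parameter $b$. It expresses their generating polynomial as a positive sum, over coloured intervals of the usual Tamari lattice, of products of linear factors. The formula is a limit of an identity between Tamari intervals and Macdonald polynomials. The same identity evaluates a five-parameter enumerator of Tamari intervals and shows that it has an $\mathfrak S_2\times\mathfrak S_3$ symmetry. Usual Tamari intervals, generalized Tamari intervals and bipartite maps of arbitrary genus are three specializations of this enumerator.
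\end{abstract}

\section{Background and main results}

Chapoton \cite{Cha} found that intervals in the Tamari lattice are counted by Tutte's formula for planar triangulations, and Bernardi and Bonichon \cite{BB} explained this by a bijection. Many coincidences of this kind are now known. Fang and Pr\'eville-Ratelle \cite{FPR} showed that the intervals of all the generalized Tamari lattices $\Tam(\nu)$ of \cite{PRV} correspond to non-separable planar maps. New intervals and greedy intervals correspond to bipartite planar maps \cite{Fang,BiF}, and there are tree models for several families \cite{FFN,BLM}. Tamari intervals also have an algebraic side. In the conjectures of Bergeron and Pr\'eville-Ratelle on trivariate diagonal harmonics \cite{BPR} they carry a labelling of the upper path and two statistics, $\dinv$ and the length $\dist$ of a longest chain. Labelled intervals were counted in \cite{BCPR}.

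The discussion in \cite{FPR} asks why the formulas and the recursive decompositions of intervals resemble those of maps. The bijections above reach only the sphere, and they give no role to $\dinv$. We show that $\dinv$, $\dist$ and the labelling are the data needed to pass from the sphere to all other surfaces.

A \emph{map} is a cellular embedding of a connected graph in a closed surface, up to homeomorphism. A \emph{rooted bipartite map} has its vertices properly coloured black and white, and a distinguished oriented corner at a black vertex. Put
\[
H_n(u,v,\mathbf p;b)=\sum_M b^{\vartheta(M)}\,u^{\mathrm{white}(M)}\,v^{\mathrm{black}(M)}\prod_{f\text{ face}}p_{\deg(f)/2},
\]
where $M$ runs over the rooted bipartite maps with $n$ edges on all surfaces. Here $\vartheta$ is the measure of non-orientability of Chapuy and Do{\l}\k{e}ga \cite{CD}, a non-negative integer that vanishes exactly on orientable maps. Thus $b=0$ counts orientable maps and $b=1$ counts all maps, and Euler's formula recovers the surface. Arbitrary maps are included, since they correspond to bipartite quadrangulations. We regard $p_k$ as the power sum $\sum_ix_i^k$, and we write $\alpha=1+b$ throughout.

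We view an interval $[P,Q]$ as a pair of plane forests on the vertex set $\{1,\dots,n\}$. Precise definitions are given in Section~\ref{sec:def}. Each vertex $j$ has a number $\ell(j)\ge0$, and these add up to $\dist(P,Q)$. The symmetric function $X_Q$ enumerates the colourings of $Q$ that are constant on ascents and separate every pair counted by $\dinv(Q)$. The set $\mathcal K_n$ of \emph{weak Kreweras intervals} is cut out of the set of Tamari intervals by a simple condition, and $\inn(P)$ is the number of internal vertices of $P$.

\begin{thm}\label{thm:maps}
For every $n\ge1$,
\begin{equation}\label{eq:main}
H_n(u,v,\mathbf p;b)=uv\sum_{[P,Q]\in\mathcal K_n}X_Q\cdot v^{\inn(P)}\prod_{j\text{ free rise}}\bigl(u+\alpha\,\ell(j)\bigr).
\end{equation}
In particular, the coefficients of $H_n$ in the monomial basis belong to $\mathbb N[u,v,1+b]$.
\end{thm}

The sum in \eqref{eq:main} has as many terms as there are \emph{planar} bipartite maps with $n$ edges. The next corollary shows how the other surfaces arise. In it, $k(i)$ is the contribution of the vertex $i$ to $\dinv(Q)$.

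\begin{cor}\label{cor:genus}
The sum of $b^{\vartheta(M)}$ over rooted bipartite maps with $n$ edges and Euler characteristic $2-g$ equals the sum, over $[P,Q]\in\mathcal K_n$, of the $g^{\rm th}$ elementary symmetric function of the multiset
\[
\{\alpha\,\ell(j): j\text{ a free rise}\}\ \cup\ \{-k(i): i\text{ a leaf of }Q\}.
\]
\end{cor}

Our second result places this formula in a family that involves all Tamari intervals. Define $c_0=1$, $c_1=1-A-B$ and $c_s=(1-A)(1-B)$ for $s\ge2$, so that
\[
c(z):=\sum_{s\ge0}c_sz^s=\frac{(1-Az)(1-Bz)}{1-z}.
\]
With $\deg_P(i)$ the number of children of $i$ in $P$, let
\[
I_n(q,t;A,B,C)=\sum_{P\le Q}q^{\dinv(Q)}\,t^{\dist(P,Q)}\prod_{i=1}^nc_{\deg_P(i)}\prod_{\substack{i\text{ leaf of }Q\\ k(i)>0}}\bigl(1-Cq^{-k(i)}\bigr),
\]
the sum being over all Tamari intervals of size $n$. For instance, $I_1=1$ and $I_2=1+q+t-A-B-C$. For the cell in row $i$ and column $j$ of a partition $\mu$, put $\chi=q^{i-1}t^{j-1}$, and let $a$ and $l$ be its arm and leg lengths. Set
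\[
W_\mu=\prod_{\square\in\mu}\frac{y\,(\chi-A)(\chi-B)(\chi-C)}{(q^l-t^{a+1})(q^{l+1}-t^a)}.
\]

\begin{thm}\label{thm:five}
We have
\begin{equation}\label{eq:five}
\sum_{n\ge1}I_n(q,t;A,B,C)\,y^n=-\frac{(1-q)(1-t)}{(1-A)(1-B)(1-C)}\cdot\frac{\sum_\mu W_\mu\sum_{\square\in\mu}\chi}{\sum_\mu W_\mu}.
\end{equation}
In particular, $I_n$ is symmetric in $q,t$ and, separately, in $A,B,C$.
\end{thm}

The polynomial $I_n$ contains three enumeration problems that have been studied separately.
\begin{enumerate}
\item At $A=B=C=0$ it counts Tamari intervals, hence planar triangulations, with the statistics of \cite{BPR}.
\item At $A=0$, its part of top degree in $(B,C)$ counts generalized Tamari intervals, hence non-separable planar maps. This gives a symmetric $q,t$-analogue of the enumeration in \cite{FPR}, with an explicit positive $\gamma$-expansion (Corollary~\ref{cor:canopy}).
\item When all five parameters tend to $1$, its leading term counts bipartite maps on all surfaces (Corollary~\ref{cor:limit}).
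\end{enumerate}

The closest earlier results are the following. At $B=1$, the polynomial $I_n$ reduces to a sum over single Dyck paths. It is then the four-variable Catalan polynomial of Haglund, Remmel and Wilson \cite{HRW}, which Zabrocki \cite{Zab} expressed through Macdonald polynomials. On the side of maps, planar objects have been used to count orientable maps of fixed genus asymptotically \cite{Chp}, one-face maps on general surfaces \cite{Ber}, and orientable maps of unfixed genus \cite{FG}. For general $b$, Buc-d'Alch\'e \cite{Buc} expands the cumulants of the $\beta$-ensemble over labelled orientable maps. We know of no earlier formula that expresses maps of positive genus through intervals of the Tamari lattice.

The proof uses the recursive decomposition of intervals from \cite{BFPR,CP} and the raising operator of Knop and Sahi \cite{KS}. Encoding Dyck paths by words in Hecke operators is an idea of Carlsson and Mellit \cite{CM}, and Ion and Wu \cite{IW} related it to Cherednik operators. The new step is a conjugation of the Cherednik operators. It turns a hypergeometric difference equation, a deformation of the equation that governs maps, into the recursion for Tamari intervals.

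\section{From intervals to forests}\label{sec:def}

A Dyck path of size $n$ defines a plane forest on $\{1,\dots,n\}$. The vertex $i$ is the $i^{\rm th}$ up step, and its strict descendants are the up steps between it and its matching down step. Vertices are thus numbered in preorder. Let $\last_Q(i)$ be the largest descendant of $i$ in $Q$, with $\last_Q(i)=i$ for a leaf. By \cite[Proposition~5]{BFPR}, we have $P\le Q$ in the Tamari lattice if and only if $\last_P(i)\le\last_Q(i)$ for all $i$. In other words, every descendant in $P$ is a descendant in $Q$. We write $\inn(Q)$ and $\lf(Q)$ for the numbers of internal vertices and of leaves.

For $P\le Q$, let $\ell(j)$ be the number of strict ancestors of $j$ in $Q$ that lie strictly below the parent of $j$ in $P$. If $j$ is a root of $P$, all its strict ancestors in $Q$ are counted. We put $\dist(P,Q)=\sum_j\ell(j)$. This is the length of a longest chain from $P$ to $Q$ (see \cite{BFPR,Pons}), although our proofs do not use this fact.

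We explore $Q$ breadth-first with a queue. At the start the queue holds the roots, from left to right. At each step we remove the first vertex $i$ of the queue, and then append its children from left to right. Let $k(i)$ be the number of other vertices in the queue when $i$ is removed. The only leaf with $k(i)=0$ is the last vertex removed. Two vertices \emph{attack} each other if they are in the queue at the same time. Writing $a_i$ for the depth of $i$, this happens for $i<j$ exactly when $a_i-a_j\in\{0,1\}$. The number of attacking pairs is therefore the usual statistic $\dinv(Q)$, and $\dinv(Q)=\sum_ik(i)$.

A \emph{rise} of $Q$ is a vertex that is the first child of its parent. A \emph{colouring} of $Q$ is a function $\kappa$ from vertices to positive integers such that each rise has the colour of its parent and attacking vertices have different colours. We put
\[
X_Q=\sum_\kappa x_{\kappa(1)}\cdots x_{\kappa(n)}.
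\]

A Tamari interval $[P,Q]$ is \emph{weak Kreweras} if $\last_P(i)=\last_Q(i)$ whenever $\last_P(i)$ is a leaf of $Q$. (Intervals of the Kreweras lattice have this property.) We denote by $\mathcal K_n$ the set of these intervals of size $n$. If $i$ is internal in $P$, then its child $i+1$ is a rise of $Q$. We \emph{mark} the largest child of $i$ in $P$ that is a rise of $Q$. The unmarked rises of $Q$ are called \emph{free}, and we put
\[
\wt(P,Q)=v^{\inn(P)}\prod_{j\text{ free rise}}(u+\alpha\,\ell(j)).
\]

\begin{exa}
Take $n=3$, and write a forest as its sequence of depths. Of the $13$ Tamari intervals, only $[010,011]$ is not weak Kreweras. The upper forest $000$ has weight $1$ and $X_Q=6m_{111}$. Each of $001$, $010$, $011$ has total weight $u+v+\alpha$ and $X_Q=m_{21}$. The forest $012$ has $X_Q=m_3$, and the five forests below it have weights $(u+\alpha)(u+2\alpha)$, $v(u+\alpha)$, $v(u+2\alpha)$, $uv$ and $v^2$. In power sums, Theorem~\ref{thm:maps} gives
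\[
\frac{H_3}{uv}=p_1^3+3(u+v+b)\,p_2p_1+\bigl(u^2+3uv+v^2+3b(u+v)+2b^2+b+1\bigr)p_3 .
\]
We read off $12$ maps on the sphere, $9$ on the projective plane, $1$ on the torus and $3$ on the Klein bottle.
\end{exa}

Finally, an interval $[P,Q]$ is \emph{synchronized} if $P$ and $Q$ have the same leaves. Its \emph{type} is the word $\nu\in\{N,E\}^{n-1}$ whose $i^{\rm th}$ letter is $N$ exactly when $i$ is a leaf. Synchronized intervals of type $\nu$ are identified with the intervals of $\Tam(\nu)$ \cite{PRV,FPR}.

\section{Recursive decompositions}

In this section we show that one operator governs both Tamari intervals and a hypergeometric series of Macdonald polynomials. It is the linear operator $\Delta$ on polynomials in $z$ defined by
\[
\Delta z^k=z\sum_{j=0}^kc_{k-j}\,(tz)^j .
\]

\subsection{Recursive decomposition of intervals}

For a forest $Q$, put
\[
L_Q(z)=\sum_{P\le Q}t^{\dist(P,Q)}z^{\mathrm{roots}(P)}\prod_ic_{\deg_P(i)},
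\]
with $L_Q=1$ when $Q$ is empty. The following is the decomposition of \cite{BFPR,CP}, with weights on degrees.

\begin{prop}\label{prop:rec}
The polynomial $L_Q$ is the product of the polynomials of the trees of $Q$. If $Q$ is a tree and $Q'$ is the forest obtained by deleting its root, then $L_Q=\Delta L_{Q'}$.
\end{prop}

\begin{proof}
A forest $P\le Q$ has no edge between different trees of $Q$, which gives the first claim. Let $Q$ be a tree. Deleting the vertex $1$ from $P$ gives a forest $P'\le Q'$. Conversely, if $P'$ has $k$ roots, we recover $P$ by choosing $j\in\{0,\dots,k\}$ and making the first $k-j$ roots children of $1$. Then $P$ has $j+1$ roots. The number $\ell$ increases by one for each of the $j$ remaining roots of $P'$, and is unchanged for the other vertices.
\end{proof}

Weak Kreweras intervals appear when the parameters tend to $1$ as follows:
\begin{equation}\label{eq:scal}
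q=e^{-\varepsilon},\qquad t=e^{\alpha\varepsilon},\qquad A=e^{-u\varepsilon},\qquad B=e^{-v\varepsilon}.
\end{equation}

\begin{prop}\label{prop:lim}
Under \eqref{eq:scal}, for every forest $Q$ of size $n$,
\[
L_Q(1)=\varepsilon^{\inn(Q)}\Bigl(\sum_{P:\ [P,Q]\in\mathcal K_n}\wt(P,Q)+O(\varepsilon)\Bigr).
\]
\end{prop}

\begin{proof}
Let $K_Q(Z)$ be the sum on the right, modified by adding $Z$ to the factor $u+\alpha\ell(j)$ of every free rise $j$ that is a root of $P$. We prove by induction that
\[
L_Q(e^{\varepsilon Z})=\varepsilon^{\inn(Q)}\bigl(K_Q(Z)+O(\varepsilon)\bigr)
\]
in $\mathbb Q[\alpha,u,v,Z][[\varepsilon]]$. Both sides are multiplicative over trees, and a single vertex has $L_Q=z$ and $K_Q=1$. So let $Q$ be a tree with $Q'$ non-empty, and put $f=L_{Q'}$.

We have $\Delta f(z)=z\,g(tz)$, where $g$ is the polynomial part of $c(1/z)f(z)$. Since $f(0)=0$,
\[
g(z)=\frac{(z-A)(z-B)f(z)/z-(1-A)(1-B)f(1)}{z-1}.
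\]
By the induction hypothesis, $g(e^{\varepsilon Z})=\varepsilon^{\inn(Q)}(g_0(Z)+O(\varepsilon))$, where
\[
g_0(Z)=h(Z)+v\,\frac{h(Z)-h(0)}{Z},\qquad h(Z)=(Z+u)K_{Q'}(Z).
\]
It remains to see that $K_Q(Z)=g_0(Z+\alpha)$.

Fix a weak Kreweras interval $[P',Q']$. Let $j_1<\dots<j_r$ be the roots of $P'$ that are rises of $Q$, and let $d_1,\dots,d_r$ be their depths in $Q'$. Here $j_1=2$ is the only rise of $Q$ that is not a rise of $Q'$, and $d_1=0$. The term of $h$ indexed by $P'$ is thus $\prod_{i}(Z+u+\alpha d_i)$ times a factor independent of $Z$. By the Leibniz rule for divided differences, this product contributes to $g_0(Z+\alpha)$ the sum
\begin{equation}\label{eq:leib}
\prod_{i=1}^r\bigl(Z+u+\alpha(d_i+1)\bigr)+\sum_{s=1}^r\ v\prod_{i<s}(u+\alpha d_i)\prod_{i>s}\bigl(Z+u+\alpha(d_i+1)\bigr).
\end{equation}

Now extend $P'$ to $P$ as in Proposition~\ref{prop:rec}. If $j$ is the first root of $P'$ that is not made a child of $1$, then $\last_P(1)=j-1$, and $j-1$ is internal in $Q$ exactly when $j$ is a rise. Hence $[P,Q]$ is weak Kreweras if and only if $j$ is one of $j_1,\dots,j_r$ or there is no such $j$. These $r+1$ choices are indexed by the number $s\in\{0,\dots,r\}$ of rises that become children of $1$. For $s\ge1$ the marked one is $j_s$. We have $\ell(j_i)=d_i$ for $i\le s$ and $\ell(j_i)=d_i+1$ for $i>s$. The weights of these choices are therefore the terms of \eqref{eq:leib}.
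\end{proof}

\subsection{A difference equation for a Macdonald series}

Fix a number $N\ge1$ of variables $x_1,\dots,x_N$, and let $s_i$ exchange $x_i$ and $x_{i+1}$. Define the operators
\[
T_i=1+\frac{x_{i+1}-qx_i}{x_{i+1}-x_i}(s_i-1),\qquad (\omega f)(x_1,\dots,x_N)=f(x_2,\dots,x_N,tx_1),
\]
\[
Y_N=T_{N-1}\cdots T_1\,\omega,\qquad Y_i=q\,T_i^{-1}Y_{i+1}T_i^{-1},\qquad \Pi=T_1\cdots T_{N-1}\,x_N .
\]
Up to scalars, and with the variables numbered backwards, these are the Demazure--Lusztig, Cherednik and raising operators of \cite{BF,Mar}, where the Macdonald parameters are $(t,q^{-1})$. We use the following standard facts from these papers.
\begin{enumerate}
\item[(F1)] The $T_i$ are invertible and satisfy the braid relations. They fix symmetric functions and commute with multiplication by them.
\item[(F2)] The $Y_i$ commute with each other, and $T_iY_iT_i=qY_{i+1}$. The operator $T_i$ commutes with $Y_j$ for $j\ne i,i+1$, and with symmetric polynomials in $Y_i,Y_{i+1}$. Moreover,
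\[
Y_{i+1}\Pi=\Pi Y_i\quad(i<N),\qquad Y_1\Pi=t\,\Pi Y_N .
\]
\item[(F3)] The polynomial ring is a direct sum of spaces $V_\mu$, indexed by partitions with at most $N$ parts and stable under all $T_i$ and $Y_i$. The space $V_\mu$ contains the symmetric Macdonald polynomial $\mathcal P_\mu=P_\mu(x;t,q^{-1})$. It has a basis of joint eigenvectors of $Y_1,\dots,Y_N$, whose eigenvalues are rearrangements of $(t^{\mu_i}q^{i-1})_{i\le N}$.
\end{enumerate}

The Cauchy identity and the specialization formula \cite[VI, (4.13), (6.17), (6.19)]{Mac} give
\[
\Theta_0:=\exp\sum_{k\ge1}\frac{p_k}{k(1-t^{-k})}=\sum_\mu\theta_\mu,\qquad
\theta_\mu=\mathcal P_\mu\prod_{(i,j)\in\mu}\frac{-t^{j}}{1-t^{a+1}q^{-l}}.
\]
Put $G(Y)=Y-A-B+AB\,Y^{-1}$. The series that we study is
\[
\Theta=\sum_\mu\theta_\mu\prod_{\square\in\mu}G(\chi).
\]
It is a symmetric power series with constant term $1$.

\begin{lem}\label{lem:hyp}
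We have $(1-Y_N^{-1})\Theta=x_N\,G(Y_N)\Theta$.
\end{lem}

\begin{proof}
On a symmetric function, $Y_N^{-1}$ replaces $x_N$ by $x_N/t$. Hence $(1-Y_N^{-1})\Theta_0=x_N\Theta_0$. Let $\mathcal G$ act on $V_\mu$ as the scalar $\prod_{\square\in\mu}G(\chi)$. It commutes with the $T_i$ and the $Y_i$, and $\Theta=\mathcal G\Theta_0$.

Let $f\in V_\mu$ be a joint eigenvector with $Y_Nf=t^{\mu_i}q^{i-1}f$. By (F2), $\Pi f$ is a joint eigenvector with the same multiset of eigenvalues, except that this one is multiplied by $t$. So $\Pi f\in V_{\mu\cup\square}$ for the cell with $\chi=t^{\mu_i}q^{i-1}$. Therefore $\mathcal G\Pi=\Pi\,G(Y_N)\mathcal G$. Cancelling the $T_i$ gives $\mathcal Gx_N=x_NG(Y_N)\mathcal G$, and we apply $\mathcal G$ to the equation for $\Theta_0$.
\end{proof}

We now conjugate the Cherednik operators. Define
\[
\eta_N=Y_N\,\frac{x_N}{1+ABx_N},\qquad \eta_i=q\,T_i^{-1}\eta_{i+1}T_i^{-1}.
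\]
Then $\eta_i=\Gamma^{-1}Y_i\Gamma$, where $\Gamma=\gamma(x_1)\cdots\gamma(x_N)$ and $\gamma(x)/\gamma(x/t)=x/(1+ABx)$. Since $\Gamma$ is symmetric, it commutes with the $T_i$ and with $\Pi$. Hence \emph{all the relations in (F2) hold with $\eta_i$ in place of $Y_i$}. (A meromorphic $\gamma$ exists for $0<|t|<1$, as a quotient of infinite products. This suffices, because the relations are identities between difference operators with rational coefficients.) Each $\eta_i$ raises the order of a power series in $x$, so power series in the $\eta_i$ are well-defined operators.

\begin{prop}\label{prop:gauge}
We have
\begin{align}
(Y_N-1)\Theta&=(1-A)(1-B)\,\frac{\eta_N}{1-\eta_N}\,\Theta,\label{eq:start}\\
\eta_1\Theta&=t\,\Pi\,c(\eta_N)\,\Theta.\label{eq:rot}
\end{align}
\end{prop}

\begin{proof}
We allow division by the variables. Write $Y=Y_N$, $\eta=\eta_N$ and $\xi=\eta^{-1}=(x_N^{-1}+AB)Y^{-1}$. By Lemma~\ref{lem:hyp},
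\[
(\xi-1)(Y-1)\Theta=\bigl(G(Y)+AB(1-Y^{-1})-Y+1\bigr)\Theta=(1-A)(1-B)\Theta .
\]
Applying $\eta$ and then $(1-\eta)^{-1}$ gives \eqref{eq:start}. The same lemma gives
\[
x_N^{-1}\Theta=\bigl(x_N^{-1}Y^{-1}+G(Y)\bigr)\Theta=(\xi+Y-A-B)\Theta .
\]
We apply $\eta$ and use \eqref{eq:start}:
\[
\eta\,x_N^{-1}\Theta=\Bigl(1+(1-A-B)\eta+(1-A)(1-B)\frac{\eta^2}{1-\eta}\Bigr)\Theta=c(\eta)\Theta .
\]
Finally, $\Theta=\Pi x_N^{-1}\Theta$ by (F1), so $\eta_1\Theta=t\,\Pi\,\eta\,x_N^{-1}\Theta$. This proves \eqref{eq:rot}.
\end{proof}

\subsection{Recursive decomposition of the Macdonald series}

Put $e_i(z)=z\eta_i/(1-z\eta_i)$. We think of $e_1(z_1)\cdots e_k(z_k)\Theta$ as a queue of length $k$. Equation \eqref{eq:rot} sends the first item of the queue to position $N$. The next lemma brings it back to the end of the queue, and on the way it splits into $r$ children.

We denote by $\ev$ the substitution $x_i=xq^{i-1}$. It satisfies $\ev\circ T_i=\ev$, and hence $\ev\circ\Pi=xq^{N-1}\ev$. At $q=1$ we have $T_i=s_i$, and a permutation $\sigma$ acts by $x_i\mapsto x_{\sigma(i)}$.

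\begin{lem}\label{lem:move}
For $1\le k\le N$ and $r\ge1$ there are polynomials $S_{k,r}$ in $T_k,\dots,T_{N-1}$, with coefficients in $\mathbb Q[q^{\pm1}]$ and equal to $0$ when $k+r-1>N$, with the following properties.
\begin{enumerate}
\item[(a)] If $h$ is fixed by $T_k,\dots,T_{N-1}$, then
\[
e_N(z)\,h=\sum_{r\ge1}(1-q)^{r-1}S_{k,r}\,e_k(z)\cdots e_{k+r-1}(z)\,h .
\]
\item[(b)] We have
\[
\ev\circ(1-q)^{r-1}S_{k,r}=\prod_{j=k}^{k+r-1}q^{j-N}\prod_{j=k}^{k+r-2}(1-q^{N-j})\cdot\ev .
\]
\item[(c)] At $q=1$, $S_{k,r}$ is a sum of permutations $\sigma$ of $\{k,\dots,N\}$, one for each injective sequence $(\sigma(k),\dots,\sigma(k+r-1))$ with $\sigma(k)=N$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit the argument $z$. If $T_if=f$, then for every $j\ge0$
\begin{equation}\label{eq:swap}
\bigl(1+(1-q^j)e_i\bigr)e_{i+1}f=q^{-1}T_i\,e_i\bigl(1+(1-q^{j+1})e_{i+1}\bigr)f .
\end{equation}
To see this, multiply both sides by the invertible operator $(1-z\eta_i)(1-z\eta_{i+1})$, which commutes with $T_i$. The two sides become
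\[
z\eta_{i+1}f-q^jz^2\eta_i\eta_{i+1}f\qquad\text{and}\qquad q^{-1}zT_i\eta_if-q^jz^2\eta_i\eta_{i+1}f,
\]
and these agree because $T_i\eta_iT_i=q\eta_{i+1}$. Applying \eqref{eq:swap} with $i=k+j$ for $j=0,\dots,r-1$ in turn, we get
\[
e_{k+1}\cdots e_{k+r}\,h=q^{-r}\,T_k\cdots T_{k+r-1}\;e_k\cdots e_{k+r-1}\bigl(1+(1-q^r)e_{k+r}\bigr)h .
\]
By downward induction on $k$, property (a) therefore holds for the operators defined by $S'_{N,r}=\delta_{r,1}$ and
\[
S'_{k,r}=q^{-r}S'_{k+1,r}\,T_k\cdots T_{k+r-1}+q^{1-r}\,\frac{1-q^{r-1}}{1-q}\,S'_{k+1,r-1}\,T_k\cdots T_{k+r-2}.
\]
Here the first term is omitted if $k+r>N$, and the second if $r=1$ or $k+r-1>N$. Property (b) follows by the same induction, using
\[
(1-q^{N-k-r+1})+q^{N-k-r+1}(1-q^{r-1})=1-q^{N-k}.
\]

At $q=1$ the induction gives $S'_{k,r}=(r-1)!\sum_U\sigma_U$. In this sum $U$ runs over the $r$-subsets of $\{k,\dots,N\}$ that contain $N$, and $\sigma_U$ is a permutation sending $k$ to $N$ and $\{k,\dots,k+r-1\}$ onto $U$. Indeed, the two terms of the recursion produce the sets with $k\notin U$ and with $k\in U$ respectively.

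We obtain $S_{k,r}$ by multiplying $S'_{k,r}$ on the right by the average of the operators $T_\pi$, over the permutations $\pi$ of $\{k+1,\dots,k+r-1\}$. This gives (c). It preserves (b), and it preserves (a) because each $T_\pi$ fixes $e_k\cdots e_{k+r-1}h$.
\end{proof}

Put $S_{k,0}=1$. Let $Q$ be a non-empty forest with $r_0$ roots, whose vertices in breadth-first order are $i_1,\dots,i_n$. We define the polynomial
\[
\mathcal X_Q=S_{1,r_0}\;\bigl(\Pi S_{k(i_1)+1,\,\deg_Q(i_1)}\bigr)\cdots\bigl(\Pi S_{k(i_n)+1,\,\deg_Q(i_n)}\bigr)\cdot1,
\]
which is homogeneous of degree $n$. It is $0$ if the queue ever has more than $N$ vertices. Both main theorems will follow from the next identity.

\begin{thm}\label{thm:master}
We have
\[
\frac{(Y_N-1)\Theta}{\Theta}=(1-A)(1-B)\sum_{Q\ne\emptyset}t^{|Q|}\,(1-q)^{\lf(Q)-1}\,L_Q(1)\,\mathcal X_Q .
\]
\end{thm}

\begin{proof}
Put $E_k(z_1,\dots,z_k)=e_1(z_1)\cdots e_k(z_k)\Theta$, with $E_0=\Theta$. Each homogeneous component of $E_k$ in $x$ is a polynomial in the $z_i$. By \eqref{eq:rot} and the relations between $\Pi$ and the $\eta_i$,
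\[
E_k(z_1,\dots,z_k)=t\,\Pi\;\frac{z_1\,c(\eta_N)}{1-tz_1\eta_N}\;E_{k-1}(z_2,\dots,z_k).
\]
The definition of $\Delta$ says exactly that
\[
\frac{z\,c(\eta_N)}{1-tz\eta_N}=\sum_{j\ge0}\eta_N^j\,\Delta z^j=\Delta\bigl(1+e_N(z)\bigr).
\]
The series $E_{k-1}$ is fixed by $T_k,\dots,T_{N-1}$. So Lemma~\ref{lem:move}(a) gives
\begin{equation}\label{eq:bfs}
E_k(z_1,\dots,z_k)=t\sum_{r\ge0}(1-q)^{\max(r-1,0)}\;\Pi S_{k,r}\;\Delta_{z_1}E_{k-1+r}(z_2,\dots,z_k,\underbrace{z_1,\dots,z_1}_{r}),
\end{equation}
where $\Delta_{z_1}$ acts on the variable $z_1$. In the same way, \eqref{eq:start} gives
\[
(Y_N-1)\Theta=(1-A)(1-B)\sum_{r_0\ge1}(1-q)^{r_0-1}S_{1,r_0}\,E_{r_0}(1,\dots,1).
\]

We substitute \eqref{eq:bfs} repeatedly into the last formula. This converges, since $\Pi$ raises the degree in $x$ and the $S_{k,r}$ preserve it. Equation \eqref{eq:bfs} is one step of the breadth-first exploration of a forest, in which the vertex removed has $r$ children. The terms that reach $E_0$ are therefore indexed by non-empty forests $Q$.

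Operators in $z$ commute with operators in $x$, so we can treat the two kinds separately. In the variables $z$, each vertex multiplies the polynomials of its children and applies $\Delta$. By Proposition~\ref{prop:rec}, the result is $L_Q(1)$. The operators in $x$ commute with multiplication by $\Theta$, and they give $\mathcal X_Q\Theta$. The exponents of $1-q$ add up to $\lf(Q)-1$.
\end{proof}

\section{Specializations}

\subsection{From forests to partitions}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
We apply $\ev$ to Theorem~\ref{thm:master}, and put $y=tx$ and $C=q^N$.

On the right side we use Lemma~\ref{lem:move}(b). Each vertex contributes $yq^{N-1}$ when it is removed, and $q^{j-N}$ when it enters the queue at position $j$. The sum of $j-1$ over all vertices is the number of attacking pairs, so these factors multiply to $y^nq^{\dinv(Q)}$. There is also a factor $1-Cq^{-j}$ for each unit increase of the length of the queue from $j\ge1$ to $j+1$, where we compare lengths between complete steps and count the initial queue as grown from length $1$. These increases are matched with the decreases from $j+1$ to $j$, that is, with the leaves $i$ having $k(i)=j$. The right side is thus
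\[
(1-A)(1-B)\sum_{n\ge1}I_n(q,t;A,B,C)\,y^n .
\]

For the left side, let $f$ be symmetric. Then $\ev(Y_if)=q^{N-i}\ev(Y_Nf)$ by the definition of $Y_i$. By (F3), the operator $\sum_i(Y_i-q^{N-i})$ acts on $V_\mu$ as the scalar $(t-1)\sum_{\square\in\mu}\chi$. Hence
\[
\ev\bigl((Y_N-1)\theta_\mu\bigr)=-\frac{(1-q)(1-t)}{1-C}\Bigl(\sum_{\square\in\mu}\chi\Bigr)\ev\theta_\mu .
\]
The specialization formula \cite[VI, (6.17)]{Mac} reads
\[
\ev\mathcal P_\mu=\prod_{(i,j)\in\mu}\frac{x\,q^{-i}\,(C-\chi)}{1-t^aq^{-l-1}} .
\]
The sums of $l$ and of $i-1$ over the cells are equal, so
\[
\ev\theta_\mu=\prod_{\square\in\mu}\frac{y\,\chi\,(\chi-C)}{(q^l-t^{a+1})(q^{l+1}-t^a)} .
\]
As $\chi\,G(\chi)=(\chi-A)(\chi-B)$, the term of $\ev\Theta$ indexed by $\mu$ is $W_\mu$. Partitions with more than $N$ rows have $W_\mu=0$.

This proves \eqref{eq:five} for $C=q^N$ and every $N\ge1$. Each coefficient of $y^n$ is a rational function of $C$, so \eqref{eq:five} holds identically. Its right side is symmetric in $A,B,C$, and conjugating the partitions exchanges $q$ and $t$.
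\end{proof}

We now return to the generalized Tamari intervals of \cite{FPR}. For a synchronized interval $[P,Q]$, let $\dinv^\circ(Q)$ be the sum of $k(i)$ over the internal vertices of $Q$. Let $\gamma_{n,j}(q,t)$ be the sum of $q^{\dinv(Q)}t^{\dist(P,Q)}$ over the Tamari intervals of size $n$ in which $P$ is a single tree, with $j$ vertices having two children and no vertex having more.

\begin{cor}\label{cor:canopy}
We have
\[
\sum_{\nu\in\{N,E\}^{n-1}}B^{|\nu|_E}C^{|\nu|_N}\sum_{P\le Q\text{ in }\Tam(\nu)}q^{\dinv^\circ(Q)}t^{\dist(P,Q)}
=\sum_{j\ge0}\gamma_{n,j}(q,t)\,(BC)^j(B+C)^{n-1-2j},
\]
and this polynomial is symmetric in $q$ and $t$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:five}, $I_n(q,t;0,B,C)=I_n(q,t;B,C,0)$. We compare the parts of total degree $n-1$ in $(B,C)$.

In the first polynomial, an interval has the factor $(1-B)^{\inn(P)}$ and $\lf(Q)-1$ factors $1-Cq^{-k(i)}$. Every internal vertex of $P$ is internal in $Q$. So the degree is at most $n-1$, with equality exactly for synchronized intervals. This gives $(-1)^{n-1}$ times the left side.

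In the second polynomial, a vertex with $s$ children in $P$ contributes degree $\min(s,2)$. The total is $n-1$ exactly when $P$ is a tree in which every vertex has at most two children. The top parts of $c_1$ and $c_2$ are then $-(B+C)$ and $BC$. This gives $(-1)^{n-1}$ times the right side.
\end{proof}

For $n=3$ both sides equal $(B+C)^2+(q+t)BC$. In general, setting all variables to $1$ gives $\frac{2(3n)!}{(n+1)!(2n+1)!}$, the number of non-separable planar maps with $n+1$ edges, by the main theorem of \cite{FPR}.

\subsection{From forests to maps}

Let $J_\mu$ be the Jack polynomial of parameter $\alpha$, and put
\[
\tau=\sum_\mu J_\mu(x)\prod_{(i,j)\in\mu}\frac{\bigl(u+\alpha(j-1)-(i-1)\bigr)\bigl(v+\alpha(j-1)-(i-1)\bigr)}{(\alpha a+l+1)(\alpha a+l+\alpha)} .
\]
The only fact about maps that we need is the theorem of Chapuy and Do{\l}\k{e}ga \cite[Theorem~1.1]{CD}, in the case $k=1$ with all their variables $q_i$ equal:
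\begin{equation}\label{eq:CD}
\sum_{n\ge1}H_n(u,v,\mathbf p;b)=\alpha\sum_ix_i\frac{\partial}{\partial x_i}\log\tau .
\end{equation}
For $b=0$ and $b=1$ these are the classical expansions in Schur functions and zonal polynomials.

\begin{lem}\label{lem:col}
At $q=1$, the polynomial $\mathcal X_Q$ is the sum of $x_{\kappa(1)}\cdots x_{\kappa(n)}$ over the colourings $\kappa$ of $Q$ with values in $\{1,\dots,N\}$ such that $\kappa(1)=N$.
\end{lem}

\begin{proof}
At $q=1$ we have $\Pi=x_1\rho$, where $\rho$ is the cycle $i\mapsto i+1$, $N\mapsto1$. Expand $\mathcal X_Q$ by Lemma~\ref{lem:move}(c). A term has the form
\[
\sigma_0\,(x_1\rho\sigma_1)\cdots(x_1\rho\sigma_n)\cdot1=\prod_{j=0}^{n-1}x_{\pi_j(1)},\qquad\text{where }\pi_j=\sigma_0\rho\sigma_1\cdots\rho\sigma_j .
\]
Read $\pi_j(i)$ as the colour of the $i^{\rm th}$ vertex in the queue after $j$ steps. The choice of $\sigma_0$ gives distinct colours to the roots, the first being $N$.

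Consider step $j+1$, in which the queue has length $k$ and the vertex removed has $r$ children. For $i<k$ we have $\pi_{j+1}(i)=\pi_j(i+1)$, so waiting vertices keep their colours. If $r\ge1$, then $\pi_{j+1}(k)=\pi_j(\rho(N))=\pi_j(1)$, so the first child receives the colour of its parent. The choices of $\sigma_{j+1}$ correspond to the ways of giving the other children distinct colours that were absent from the queue.

Each colouring with $\kappa(1)=N$ is thus obtained exactly once, and $\pi_j(1)$ is the colour of the vertex removed at step $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Both sides of \eqref{eq:main} are polynomials in $\alpha$, so we may assume $\alpha>0$. We make the substitution \eqref{eq:scal} in Theorem~\ref{thm:master}, and compare the components of degree $n$ in $x$ as $\varepsilon\to0$.

The polynomial $\mathcal P_\mu$ tends to $J_\mu/\prod_\square(\alpha a+l+1)$ \cite[VI.10]{Mac}. For the cell $(i,j)$ we have
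\[
\frac{-t^j}{1-t^{a+1}q^{-l}}=\frac{1+O(\varepsilon)}{\varepsilon(\alpha a+l+\alpha)},\qquad
G(\chi)=\varepsilon^2(u+d)(v+d)+O(\varepsilon^3),
\]
where $d=\alpha(j-1)-(i-1)$. Hence $\Theta(x/\varepsilon)=\tau(x)+O(\varepsilon)$ in each degree. By (F1),
\[
\frac{(Y_N-1)\Theta}{\Theta}=T_{N-1}\cdots T_1\Bigl(\frac{\Theta(tx_1,x_2,\dots,x_N)}{\Theta(x_1,x_2,\dots,x_N)}-1\Bigr).
\]
The operator in front tends to a permutation that sends $x_1$ to $x_N$. So the component of degree $n$ of the left side is $\varepsilon^{n+1}$ times that of $\alpha x_N\,\partial\log\tau/\partial x_N$, up to $O(\varepsilon^{n+2})$.

On the right side, $(1-A)(1-B)=uv\,\varepsilon^2+O(\varepsilon^3)$ and $1-q=\varepsilon+O(\varepsilon^2)$. We apply Proposition~\ref{prop:lim} and Lemma~\ref{lem:col}. Since $\inn(Q)+\lf(Q)=n$, every forest contributes at order $\varepsilon^{n+1}$. We conclude that the component of degree $n$ of $\alpha x_N\,\partial\log\tau/\partial x_N$ is
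\[
uv\sum_{[P,Q]\in\mathcal K_n}\wt(P,Q)\sum_{\kappa:\ \kappa(1)=N}x_{\kappa(1)}\cdots x_{\kappa(n)} .
\]
By symmetry the same holds with any colour in place of $N$. Summing over colours and using \eqref{eq:CD} proves \eqref{eq:main} in $N$ variables. As $N$ is arbitrary, the theorem follows.
\end{proof}

To count faces without their degrees we set every $p_k$ equal to $w$, and we write $H_n(u,v,w;b)$ for the result.

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
For a positive integer $w$, setting all $p_k=w$ in $X_Q$ counts colourings with $w$ colours. A colouring is constant on each maximal chain of first children, and each such chain ends at a leaf. Colour the chains in the reverse of the order in which their leaves are removed. When we reach the leaf $i$, the coloured chains that attack its chain are those of the $k(i)$ vertices waiting when $i$ is removed. These attack each other, so they have distinct colours. Hence $X_Q$ becomes $\prod_{i\text{ leaf}}(w-k(i))$, and
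\begin{equation}\label{eq:three}
H_n(u,v,w;b)=uv\sum_{[P,Q]\in\mathcal K_n}v^{\inn(P)}\prod_{j\text{ free rise}}(u+\alpha\ell(j))\prod_{i\text{ leaf of }Q}(w-k(i)).
\end{equation}
Each summand has $n$ linear factors. Set $u=v=w$. By Euler's formula, the maps of Euler characteristic $2-g$ give the coefficient of $w^{n+2-g}$.
\end{proof}

\begin{cor}\label{cor:limit}
As $\varepsilon\to0$,
\[
I_n\bigl(e^{-\varepsilon},e^{(1+b)\varepsilon};e^{-u\varepsilon},e^{-v\varepsilon},e^{-w\varepsilon}\bigr)=\varepsilon^{n-1}\,\frac{H_n(u,v,w;b)}{uvw}+O(\varepsilon^n).
\]
\end{cor}

\begin{proof}
We have $1-Cq^{-k}=\varepsilon(w-k)+O(\varepsilon^2)$. Apply Proposition~\ref{prop:lim} to each upper forest, and compare with \eqref{eq:three}.
\end{proof}

\section{Discussion}

Corollary~\ref{cor:limit} gives one answer to the question of why intervals behave like maps: the two enumerations are specializations of the same polynomial. The symmetry of $I_n$ in $A,B,C$ deforms the classical symmetry between white vertices, black vertices and faces. Its symmetry in $q,t$ deforms the duality $\alpha\leftrightarrow1/\alpha$ of Jack polynomials. In Tutte's decomposition in positive genus, some terms join two boundaries, so the decomposition is not tree-like. In \eqref{eq:bfs} the only trace of this interaction is the dependence on the queue, which is why plane forests suffice.

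Our proofs are not bijective, and we do not treat the $m$-Tamari lattices with $m>1$ individually. For $b=0$ or $b=1$, each monomial coefficient in \eqref{eq:main} counts maps with coloured faces on one side and decorated intervals on the other, so there should be a bijection, extending the one-face constructions such as \cite{Ber}. It would also be natural to look for a formula for constellations on all surfaces in terms of $m$-Tamari intervals. Lemma~\ref{lem:hyp} holds for every Laurent polynomial $G$, but Proposition~\ref{prop:gauge} uses the fact that $YG(Y)$ is quadratic. Finally, the statistics $\dinv^\circ$ and $\dist$ of Corollary~\ref{cor:canopy} can be carried to non-separable planar maps by the bijection of \cite{FPR}. We do not know an involution on these maps that exchanges them.

\end{document}
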